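# On Approximating Odd Cycle Transversals of Disk Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** An odd cycle transversal of a graph $G$ is a set $S$ of vertices such that $G\setminus S$ is bipartite. Finding a smallest one is NP-hard even for planar graphs. It is a long-standing question whether the problem has a polynomial-time approximation scheme (PTAS) on planar graphs or on unit disk graphs. For unit disk graphs, the best known ratio is only slightly below 3. In this paper, we give a PTAS for all disk graphs, and even all pseudo-disk graphs, that come with a geometric representation. The same algorithm handles planar graphs with arbitrary vertex weights.

We build on the approach of Biedl and Murali to vertex cuts in graphs with crossings. After a few deletions, a disk graph has a plane subgraph whose vertex cuts extend to vertex cuts of the whole graph. We split this subgraph into pieces. The radial planarisation of each piece has bounded radius if we count only face vertices and vertices close to a suitable pair of solutions. This structure lets us find a near-optimal solution by dynamic programming.

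## 1 Introduction

A *disk graph* has one vertex for each of a family of closed disks in the plane, and an edge whenever two disks intersect. If all radii are equal, it is a *unit disk graph*. Every planar graph is a disk graph, by Koebe's theorem, but disk graphs can contain arbitrarily large cliques and so exclude no minor. It is natural to ask how much of the algorithmic theory of planar graphs survives in this larger class.

In this paper, we study odd cycle transversals, a problem also known as *bipartization*. An *odd cycle transversal* of $G$ is a set of vertices whose removal makes $G$ bipartite. We write $\mathrm{opt}(G)$ for the minimum size of such a set, or its minimum weight if the vertices are weighted.

### 1.1 Literature Review

For general graphs, no constant-factor approximation exists under the Unique Games Conjecture [2]. For planar graphs, the edge-deletion version is solvable in polynomial time [18], but the vertex version is NP-hard [10]. Goemans and Williamson [16] gave primal-dual algorithms for planar graphs, with a stated ratio of $9/4$. Berman and Yaroslavtsev [4] revisited that framework and proved a ratio of $2.4$.

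Triangle-free disk graphs are planar, so removing disjoint triangles first gives a 3-approximation for disk graphs. This remained the best bound, even for unit disks, until Lokshtanov, Panolan, Saurabh, Xue and Zehavi [22] obtained $3-\alpha$ for some constant $\alpha>0$. Their algorithm also applies to pseudo-disks and needs no representation. They describe the existence of a PTAS on planar graphs or unit disk graphs as a long-standing open question (see also [17]).

The usual tools do not answer this question. Baker's technique [1] cuts the graph into overlapping slices, but an odd cycle need not lie in any slice. The approximation schemes of [21] for deletion problems on disk graphs do not cover odd cycles. The schemes for planar graphs [7], map graphs [8] and geometric intersection graphs [19] address connection problems such as Steiner tree.

#### 1.1.1 Vertex Cuts in Graphs with Crossings

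Our starting point is the work of Biedl and Murali [6], which extends that of Eppstein [12]. They consider 1-plane graphs $G$ without *$\times$-crossings*, meaning that any two crossing edges are joined by a third edge. They form a plane graph $\Lambda(G)$, the *radial planarisation*, by placing a vertex at every crossing and in every face. Their argument then has two parts.

First, a minimal vertex cut yields a *co-separating triple*: a single set that separates both $G$ and $\Lambda(G)$. Second, a small cut has bounded diameter in $\Lambda(G)$, even if it is widely spread in $G$. Breadth-first layers therefore confine it to a plane graph of bounded radius, where a tree decomposition of bounded width is available.

Disk graphs also have no $\times$-crossings. If we draw edges as segments between centres, then a crossing point lies in one disk from each of the two edges, and these two disks are adjacent. So one may hope for co-separation in disk graphs too. The main obstacle is that an odd cycle transversal has unbounded size, and hence need not have bounded diameter.

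### 1.2 Our Contribution

We answer the question for both classes. A family of *pseudo-disks* consists of closed Jordan regions whose boundaries pairwise cross at most twice. We assume that it is in general position and is given by the arrangement of its boundaries.

**Theorem 1.** *Let $0<\varepsilon\le1$, and let $G$ be the intersection graph of a given family of $n$ disks or pseudo-disks. An odd cycle transversal of size at most $(1+\varepsilon)\,\mathrm{opt}(G)$ can be computed deterministically in time $n^{O(1/\varepsilon^{26})}$.*

**Theorem 2.** *Let $0<\varepsilon\le1$, and let $G$ be a vertex-weighted planar graph on $n$ vertices. An odd cycle transversal of weight at most $(1+\varepsilon)\,\mathrm{opt}(G)$ can be computed deterministically in time $n^{O(1/\varepsilon^{2})}$.*

All running times suppress a factor polynomial in the bit length of the input.

Both theorems follow from one result about *thickenings* of plane graphs. A thickening is a graph $G$ with a plane spanning subgraph $H$ along which all edges of $G$ can be routed locally. This gives co-separation between $H$ and $G$. We show that a disk graph becomes a thickening after deletions that cost little.

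To obtain bounded radius, we start from any known transversal. We cut $H$ into pieces in which this transversal can send a flow of low congestion to the outer face. The flow gives a tree whose paths, on average, meet an unknown optimum only a constant number of times. We then take breadth-first layers around the good part of this tree, and discard the optimum beyond a light layer. What remains is described by a tree of states from a family of polynomial size. The algorithm cannot compute the layers, but it can list the states, and this suffices.

**Borrowed Ideas.** Co-separation and the use of bounded radius in the radial planarisation come from [6, 12]. The choice of a light layer is Baker's [1]. Our two deletion rules for disk graphs follow the preprocessing in [20, 21]. Comparing an optimal colouring with a known one is the basis of iterative compression [24], and describing parity by dual walks goes back to Hadlock [18]. Cutting until a flow exists is in the spirit of well-linked decompositions [9] and of the removal of dense regions in [3]. Dynamic programming over intervals of a cyclic order goes back to Erickson, Monma and Veinott [13]. The main new ingredient is the structure theorem (Theorem 16).

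**Organisation of the Paper.** Section 2 fixes notation, and Section 3 introduces thickenings and drained sets. Section 4 reduces disk graphs to thickenings. Section 5 describes the structure of near-optimal transversals, and Section 6 turns this description into an algorithm. Section 7 lists some questions that remain.

## 2 Preliminaries

The graph $G$ is simple, has $n$ vertices, and has positive integer vertex weights $w$. For disk graphs and pseudo-disk graphs, all weights are 1. For a vertex set $X$, we write $w(X)$ for its total weight and $N(X)$ for the set of vertices outside $X$ that have a neighbour in $X$. We put $N[v]:=N(v)\cup\{v\}$. An *interval* of a cyclic order is a set of consecutive elements, possibly none or all of them.

**Edge Sets and Cuts.** We add edge sets modulo 2, so $J+J'$ is the symmetric difference. The *cut* $\delta(D)$ is the set of edges of $G$ with exactly one end in $D$. Sums of cuts are cuts, and we write $J\equiv J'$ if $J+J'$ is a cut. A vertex set $S$ *covers* $J$ if every edge of $J$ has an end in $S$. It *fixes* $J$ if it covers some $J'\equiv J$.

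**Observation 3.** *A set $S$ is an odd cycle transversal if and only if it fixes $E(G)$. If $S$ fixes $J_1$ and $J_2$, then it fixes $J_1+J_2$. Whether $S$ fixes $J$ can be tested in linear time.*

*Proof.* The set $E(G)+\delta(D)$ consists of the monochromatic edges of the 2-colouring $(D,V(G)\setminus D)$, which proves the first claim. If $S$ covers two sets, then it covers their sum, which proves the second. For the third, try to 2-colour $G\setminus S$ so that exactly the edges of $J$ are bichromatic. ∎

**Plane Graphs.** Let $H$ be a connected simple plane graph on $n\ge2$ vertices. The *rotation* at a vertex is the clockwise order of its edges. A *dual walk* is the sequence of edges crossed by a curve that runs from one face to another and avoids all vertices. We identify it with the sum of these edges. By planar duality, two dual walks between the same two faces differ by a cut of $H$.

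Following [6], the graph $\Lambda(H)$ is obtained by placing a *face vertex* in every face and joining it to every corner of that face. It may have parallel edges. It has $2|E(H)|\le6n$ faces, all of them triangles. We denote the face vertex of the outer face by $r$, and we root all trees in $\Lambda(H)$ at $r$.

**Trees in $\Lambda(H)$.** We use two standard facts. The first is the construction by which Eppstein [12] bounds treewidth in terms of radius.

**Fact 4.** *Let $T$ be a spanning tree of $\Lambda(H)$. Joining faces across the edges not in $T$ gives a tree $\mathcal D$ of maximum degree at most 3 on the faces of $\Lambda(H)$. Deleting the edge of $\mathcal D$ that corresponds to $e\notin T$ splits the faces into the two sides of the fundamental cycle of $e$.*

*For a face $\tau$, let the bag $B_\tau$ consist of the vertices on the paths of $T$ from the three corners of $\tau$ to $r$. These bags form a tree decomposition. In particular, the faces whose bags meet a given connected vertex set form a subtree of $\mathcal D$.*

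A *half-edge* is a pair $(z,e)$, where $e$ is an edge of $\Lambda(H)$ and $z$ is an end of $e$. The *tour* of a tree $T$ (see [5]) is the cyclic order in which a closed curve hugging $T$ passes the half-edges at vertices of $T$. Formally, if $e\notin T$, then the successor of $(z,e)$ is the next half-edge in the rotation at $z$. If $e=zz'\in T$, then it is the half-edge after $(z',e)$ in the rotation at $z'$.

**Fact 5.**

1. *Let $T_0$ be a subtree of $T$. The tour of $T_0$ is the restriction of the tour of $T$ to the half-edges at vertices of $T_0$. If a component of $T\setminus V(T_0)$ is attached to $z\in V(T_0)$ by the edge $e$, then the half-edges at its vertices form an interval that directly follows $(z,e)$.*
2. *Let $T$ be spanning, and choose a side of the fundamental cycle of an edge $e\notin T$. Some interval of the tour contains all half-edges of the edges strictly on that side, and no half-edge of an edge strictly on the other side.*

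The first part follows by deleting leaves one at a time. The second holds because the curve hugging $T$ crosses the cycle only at the two half-edges of $e$.

## 3 Building Blocks

We need two concepts. Thickenings let us cut a non-planar graph by cutting a plane one. Drained sets provide the trees along which the algorithm works.

### 3.1 Thickenings

Let $H$ be a plane spanning subgraph of $G$. Suppose that every edge $f$ of $G$ is directed and has a *route* $W_f$, which is a path in $H$ from the tail of $f$ to its head. We require $W_f=f$ for $f\in E(H)$. Let $\pi(f)$ be the first edge of $W_f$.

On $W_f$, the tail of $f$ *owns* the first vertex and the head of $f$ *owns* all other vertices. Define
$$K(v):=\{v\}\cup\{z: v\text{ owns }z\text{ on some route}\},\qquad \beta(z):=\{v: z\in K(v)\}.$$
Each $K(v)$ is connected in $H$. For a vertex set $X$, we let $K(X)$ and $\beta(X)$ be the corresponding unions. Both contain $X$.

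**Definition 6 (Thickening).** The graph $G$, with these routes, is a *$c$-thickening with skeleton $H$* if, for every vertex $v$, each of the sets $K(v)$ and $\beta(v)$ has size at most $c$ and weight at most $c\cdot w(v)$.

Every weighted plane graph is a 1-thickening of itself. For $Y\subseteq V(G)$, let $G\langle Y\rangle$ be the graph on $Y$ formed by the edges whose routes lie in $H[Y]$. It is a $c$-thickening with skeleton $H[Y]$, because the sets $K(v)$ and $\beta(v)$ can only shrink.

**Observation 7 (Co-separation).** *If $z$ lies on $W_f$, then $f$ has an end in $\beta(z)$. Hence, for any $C\subseteq V(G)$, every edge of $G\setminus\beta(C)$ belongs to $G\langle Y\rangle$ for some component $Y$ of $H\setminus C$.*

*Proof.* The owner of $z$ on $W_f$ is an end of $f$ and lies in $\beta(z)$. So the route of an edge of $G\setminus\beta(C)$ avoids $C$. ∎

Edge cuts transfer as well. For an edge $e$ of $H$, let $L(e)$ be the set of edges of $G$ whose routes use $e$. For $P\subseteq E(H)$, let $L(P):=\sum_{e\in P}L(e)$.

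**Observation 8.** *If $P$ and $P'$ are dual walks between the same two faces of a connected skeleton $H$, then $L(P)\equiv L(P')$.*

*Proof.* The set $P+P'$ is the cut of $H$ defined by some vertex set $X$. A route uses this cut an odd number of times if and only if exactly one of its ends lies in $X$. Hence $L(P)+L(P')=\delta(X)$. ∎

### 3.2 Drained Sets

**Definition 9 (Drained Set).** Let $q\ge1$ be an integer. A vertex set $A$ of a weighted plane graph is *$q$-drained* if there is a flow in which every $a\in A$ sends $w(a)$ units to the vertices on the outer face, and at most $q\cdot w(v)$ units enter any vertex $v$ along edges.

Any set can be made drained by deleting vertices of small total weight.

**Lemma 10.** *Given a weighted plane graph $H$ and $A\subseteq V(H)$, we can find in polynomial time a set $C$ with $w(C)\le w(A)/q$ such that $A\cap Y$ is $q$-drained in $H[Y]$ for every component $Y$ of $H\setminus C$.*

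*Proof.* Call a non-empty set $Y$ an *island* if $q\cdot w(N(Y))\le w(A\cap Y)$ and all vertices outside $Y$ lie in the outer face of $H[Y]$. The set $V(H)$ is an island. We show that if $A\cap Y$ is not $q$-drained in $H[Y]$ for an island $Y$, then we can find a smaller island.

Split every $v\in Y$ into an arc $v^-v^+$ of capacity $q\cdot w(v)$. For every edge $uv$ of $H[Y]$, add arcs $u^+v^-$ and $v^+u^-$ of infinite capacity. Join a source to $a^+$ with capacity $w(a)$ for each $a\in A\cap Y$. Join $v^+$ to a sink with infinite capacity for each $v$ on the outer face of $H[Y]$.

By assumption, a minimum cut has capacity less than $w(A\cap Y)$. Let $Y'$ consist of the vertices $v$ with $v^+$ on the source side. No vertex of $Y'$ is on the outer face of $H[Y]$, and therefore $N(Y')\subseteq Y$. The cut contains the source arcs of $(A\cap Y)\setminus Y'$ and the arcs $v^-v^+$ for $v\in N(Y')$. Hence $q\cdot w(N(Y'))<w(A\cap Y')$.

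Let $Y''$ be $Y'$ together with all vertices in bounded faces of $H[Y']$. Then $N(Y'')\subseteq N(Y')$, so $Y''$ is an island. The outer face of $H[Y]$ and the vertices on it lie in the outer face of $H[Y']$. Thus $Y''\subsetneq Y$.

After at most $n$ steps, we reach an island $Y$ in which $A\cap Y$ is drained. Add $N(Y)$ to $C$, delete $Y\cup N(Y)$, and repeat on the remaining graph. The islands so chosen are disjoint, so $w(C)\le w(A)/q$. Every component of $H\setminus C$ is a component of one of them and inherits its flow. ∎

The flow gives a short list of trees. For any light set, one of these trees has paths that meet the set rarely on average.

**Lemma 11.** *Let $A\neq\emptyset$ be $q$-drained in a connected plane graph $H$ with at least two vertices. We can compute in polynomial time a list of $O(n)$ trees in $\Lambda(H)$, each containing $A\cup\{r\}$ and no face vertex other than $r$, with the following property. For every $M\subseteq V(H)$, some tree $T$ in the list satisfies*
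$$\sum_{a\in A}w(a)\cdot|\{x\in M: x\text{ is a proper ancestor of }a\text{ in }T\}|\le q\cdot w(M).\tag{1}$$

*Proof.* Extend the flow from the outer face to $r$, and cancel its directed cycles. At every vertex with positive outflow, choose one outgoing arc with positive flow. These arcs form a tree directed towards $r$ that contains $A$. Its *tree flow* sends $w(a)$ units from each $a\in A$ to $r$ along the tree.

Subtract the largest multiple of the tree flow that keeps all arcs non-negative. At least one arc becomes empty, and all supplies decrease by the same factor. Repeat until the supplies are zero. This writes the flow as a convex combination of $O(n)$ tree flows.

The left side of (1) is the total amount of tree flow that enters vertices of $M$. Its average over the convex combination is at most $q\cdot w(M)$. ∎

## 4 Disk Graphs

We now show that disk graphs reduce to thickenings. Throughout this section, "disk" may also be read as "pseudo-disk".

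**Theorem 12.** *Let $G$ be the intersection graph of a given family of disks, and let $p\ge3$ be an integer. In polynomial time, we can find a set $R\subseteq V(G)$ and present $G\setminus R$ as a $c$-thickening with $c=O(p^3)$, such that*
$$|R|+\Big(1+\frac1p\Big)\,\mathrm{opt}(G\setminus R)\le\frac{p}{p-2}\,\mathrm{opt}(G).$$

The skeleton will come from a *support* of the family. This is a graph on the disks in which, for every point, the disks containing that point induce a connected subgraph. The next two lemmas are known.

**Lemma 13.** *Every finite family of disks has a planar support, and one can be computed in polynomial time.*

*Proof.* For pseudo-disks, this is due to Raman and Ray [23]. They prove that, for two families $\mathcal R,\mathcal B$ of connected non-piercing regions, there is a planar graph on $\mathcal B$ in which the regions meeting any one member of $\mathcal R$ induce a connected subgraph. It can be computed in time polynomial in the size of the arrangement, and $\mathcal R$ may be a set of points. We take one point from every cell of the arrangement.

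For ordinary disks, we recall a direct argument (compare [15]). Call a disk *maximal* if no other disk contains it, keeping one copy of equal disks. Attach every other disk as a leaf to a maximal disk that contains it. For a maximal disk $v$ with centre $o_v$ and radius $\rho_v$, let $d_v(x):=\|x-o_v\|-\rho_v$. The Voronoi diagram of these functions can be computed in polynomial time [14]. The cell of $v$ is star-shaped and has $o_v$ in its interior. Joining two maximal disks whenever their cells share an arc therefore gives a planar graph.

Let $x$ lie in a maximal disk $v$. If a point $y$ of the segment $xo_v$ lies in the cell of $u$, then
$$d_u(x)\le\|x-y\|+d_u(y)\le\|x-y\|+d_v(y)=d_v(x)\le0,$$
so $u$ contains $x$. The cells at any single point induce a connected subgraph. Following the segment, we thus connect $v$ to the cells at $x$ using only disks that contain $x$. ∎

**Lemma 14.** *If no point lies in $p$ disks of a family of $n'$ disks, then its intersection graph has at most $9pn'$ edges.*

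*Proof.* We use the sampling argument of Clarkson and Shor [11]. Keep each disk independently with probability $1/p$. For each edge $uv$, fix a point in both disks. With probability at least $p^{-2}(1-1/p)^{p-1}\ge1/(3p^2)$, the kept disks containing this point are exactly $u$ and $v$. In that case, $uv$ is an edge of every support of the kept family. A planar support has at most $3n'/p$ edges in expectation, and the bound follows. ∎

*Proof of Theorem 12.* We first remove points of large depth, then remove vertices that lie in many triangles, and finally choose the routes.

**Step 1: Cliques.** While $p$ remaining disks share a point, delete these $p$ disks. Let $R_1$ be the set of deleted vertices, and let $G_1:=G\setminus R_1$. Every transversal contains at least $p-2$ vertices of each deleted clique. Hence
$$|R_1|\le\frac p{p-2}\big(\mathrm{opt}(G)-\mathrm{opt}(G_1)\big).\tag{2}$$
Lemma 14 applies to all induced subgraphs of $G_1$.

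**Step 2: Neighbourhoods.** Let $m:=9p(p+1)$. For each vertex $v$ of $G_1$, compute a maximal matching among its neighbours in $G_1$. Let $R_2$ be the set of vertices whose matching has at least $m$ edges, and let $G_2:=G_1\setminus R_2$.

Let $O$ be an optimal transversal of $G_1$. As $O$ meets all triangles, each vertex of $R_2\setminus O$ has at least $m$ neighbours in $O$. Lemma 14 gives $m|R_2\setminus O|\le9p(|R_2\setminus O|+|O|)$, that is, $|R_2\setminus O|\le|O|/p$. Since $O\setminus R_2$ is a transversal of $G_2$, we get $|R_2|+\mathrm{opt}(G_2)\le(1+1/p)|O|$. Therefore
$$|R_2|+\Big(1+\frac1p\Big)\mathrm{opt}(G_2)\le\Big(1+\frac1p\Big)^2\mathrm{opt}(G_1)\le\frac p{p-2}\,\mathrm{opt}(G_1).$$
Adding (2) proves the inequality of the theorem for $R:=R_1\cup R_2$.

**Step 3: Routes.** We now work in $G_2$. Let $\Gamma(v)$ consist of $v$ and the surviving ends of the matching computed for $v$. Then $|\Gamma(v)|<2m$. By maximality of the matching, $\Gamma(v)$ covers all edges with both ends in $N[v]$.

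Take a planar support of the disks of $G_2$ and delete the edges that are not in $G_2$. The result $H$ is still a support. By Lemma 14, every induced subgraph of $G_2$ has a vertex of degree at most $18p$. So we can direct the edges of $G_2$ with all out-degrees at most $18p$. For an edge $f\notin E(H)$, pick a point common to its two disks, and let $W_f$ be a path in $H$ through disks containing that point. The vertices of every route then form a clique of size less than $p$.

To bound $|K(v)|$, consider an edge $f$ with tail $u$ and head $v$. Fewer than $2m$ such edges have $u\in\Gamma(v)$. If $u\notin\Gamma(v)$, then every other vertex $z$ of $W_f$ lies in $\Gamma(v)$, because $uz$ is an edge within $N[v]$. Hence $|K(v)|\le2m+2mp$.

To bound $|\beta(z)|$, let $v\in\beta(z)\setminus\{z\}$. Then $z$ is an inner vertex of the route of an edge $uv$ with head $v$. This edge lies within $N[z]$. So either $v\in\Gamma(z)$, or $v$ is an out-neighbour of a vertex of $\Gamma(z)$. Hence $|\beta(z)|\le2m+2m\cdot18p$.

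All weights are 1, so $G_2$ is a $c$-thickening for $c:=2m(18p+1)$. ∎

## 5 The Structure of Near-Optimal Transversals

Fix positive integers $c$ and $q$. A *piece* consists of the following:

- a $c$-thickening $G$ whose skeleton $H$ is connected and has at least two vertices;
- an edge set $E_0\equiv E(G)$;
- a non-empty set $A$ that is $q$-drained in $H$, such that $\pi(f)$ has an end in $A$ for every $f\in E_0$.

In Section 6, the set $E_0$ will consist of the monochromatic edges of a known colouring. We write $\Lambda:=\Lambda(H)$ and use the constants
$$b:=3c^3q^2,\qquad \ell:=2b+c+3,\qquad k:=13c\ell.$$

Assign each $f\in E_0$ to one half-edge $(a,\pi(f))$ with $a\in A$. For a half-edge $(z,e)$ of $\Lambda$, let $g(z,e)$ be the set of edges assigned to it. For an edge $e$ of $H$, an end $z$ of $e$, and $v\in\beta(z)$, let
$$L(z,e,v):=\{f\in L(e): v\text{ owns }z\text{ on }W_f\}.$$

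Let $T$ be a tree from Lemma 11. For $z\in V(T)$, let $A_z$ be the set of vertices of $A$ in the subtree of $z$. The *basic vertex sets* are the sets $\{v\}$, $\beta(v)$ and $\beta(A_z)$. The *basic edge sets* are of three types:

- **(E1)** $L(P)$, where $P$ is one fixed dual walk for each pair of faces of $H$;
- **(E2)** $\sum_{e\in I}L(z,e,v)$, where $z\in V(H)$, $v\in\beta(z)$, and $I$ is an interval of the rotation of $H$ at $z$;
- **(E3)** $\sum_{(z,e)\in I}g(z,e)$, where $I$ is an interval of the tour of $T$.

Let $\mathcal U$ be the family of unions of at most $k$ basic vertex sets. Let $\mathcal Y$ be the family of sums of at most $k$ basic edge sets. Both families contain $\emptyset$ and can be listed in time $n^{O(k)}$. Note that $E_0$ is of type (E3).

**Definition 15 (Certificate).** A *certificate* for $T$ is a rooted tree with at most $6n$ nodes, each with at most two children. Every node $\tau$ carries sets $y_\tau\in\mathcal Y$ and $U_\tau\in\mathcal U$ such that:

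1. $y_\tau=E_0$ if $\tau$ is the root;
2. $U_\tau$ fixes $y_\tau+\sum_\sigma y_\sigma$, where $\sigma$ ranges over the children of $\tau$.

Let $Z_\tau$ be the vertex set carried by the parent of $\tau$, with $Z_\tau:=\emptyset$ at the root. The *cost* of the certificate is $\sum_\tau w(U_\tau\setminus Z_\tau)$.

**Theorem 16.** *For every piece, one of the trees from Lemma 11 has a certificate of cost at most $\mathrm{opt}(G)+(\mathrm{opt}(G)+w(A))/q$.*

*Proof.* The proof has four steps. We first build a spanning tree of $\Lambda$ whose root paths contain few *marked* vertices (Lemma 18). Next, we distribute a near-optimal solution over the edges of $H$, so that the share of each edge is paid for at one of its ends (Lemma 19). We then show that the shares on one side of a fundamental cycle add up to a member of $\mathcal Y$, up to a cut (Lemma 20). Finally, Fact 4 assembles the certificate.

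**Step 1: A spanning tree of small radius.** Let $O$ be an optimal transversal. It fixes $E_0$, so there is a vertex set $D$ such that $O$ covers $E_0+\delta(D)$. Let
$$M:=K(\beta(A\cup O)).$$
Then $A\cup K(O)\subseteq M$ and $w(M)\le c^2(w(A)+w(O))$. Outside $M$, membership in $D$ is locally constant.

**Lemma 17.** *Let $z\in V(H)\setminus M$. Then $\beta(z)$ is contained in $D$ or disjoint from $D$. If $z'\notin M$ is a neighbour of $z$ in $H$, then $D$ contains both or neither of $z,z'$.*

*Proof.* Let $e\in E(H)\cap\delta(D)$. If $e\in E_0$, then $e=\pi(e)$ has an end in $A$. Otherwise $e\in E_0+\delta(D)$, and $e$ has an end in $O$. As $A\cup O\subseteq M$, the second claim follows.

Now let $v\in\beta(z)$. The set $K(v)$ avoids $A\cup O$, since otherwise $z\in K(v)\subseteq M$. So the connected graph $H[K(v)]$ has no edge in $\delta(D)$. Hence $v\in D$ if and only if $z\in D$. ∎

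Choose a tree $T$ that satisfies (1) for $M$. Let $T_0$ be the subtree of those vertices whose path to $r$, ends included, contains at most $b$ vertices of $M$. Let $A^*:=A\setminus V(T_0)$. Each vertex of $A^*$ has at least $b$ proper ancestors in $M$, so
$$w(A^*)\le q\cdot w(M)/b.\tag{3}$$

A *gate* is a vertex of $T$ outside $T_0$ whose parent is in $T_0$. Every gate lies in $M$. Its parent is not $r$, since $b\ge1$, so it is joined to its parent by an edge of $H$. The sets $A_z$ of the gates $z$ partition $A^*$.

Define the length of a path in $\Lambda$ as the number of its vertices, other than the first, that are face vertices or lie in $M$. The *depth* of a vertex $x$ is the least length of a path from $T_0$ to $x$. By averaging, there is $j\in\{2,\dots,b+1\}$ such that the set $C$ of vertices of $M$ with depth $j$ satisfies
$$w(C)\le w(M)/b.\tag{4}$$

A vertex is *shallow* if its depth is less than $j$. Along an edge, the depth increases by at most one, and only on entering a face vertex or a vertex of $M$. Therefore:
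$$\text{if }xy\in E(H),\ x\text{ is shallow and }y\text{ is not, then }y\in C\text{ and }x\notin V(T_0).\tag{5}$$

We *mark* all face vertices, and all vertices of $M$ with depth at most $j+c$.

**Lemma 18.** *There is a spanning tree $T^+\supseteq T_0$ of $\Lambda$ in which every path to $r$ contains at most $\ell$ marked vertices.*

*Proof.* The graph $H$ is connected and contains a neighbour of $r$, which has depth at most 1. From any $x\in V(H)$, we can therefore walk in $H$ until we first reach a vertex $y$ of depth at most $j+c$. No vertex before $y$ is marked. So $x$ can be reached from $T_0$ by a path with at most $j+c$ marked vertices, not counting its first vertex. For a face vertex, the bound is $j+c+1$.

Extend $T_0$ by a shortest-path forest, where now only marked vertices count. A path to $r$ within $T_0$ has at most $b+1$ marked vertices, including $r$. The total is at most $(j+c+1)+(b+1)\le\ell$. ∎

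**Step 2: Distributing the solution.** For an edge $e$ of $H$ and an end $z$ of $e$, let
$$h(z,e):=\sum_{v\in\beta(z)\cap D}L(z,e,v).$$
This is the set of edges $f\in L(e)$ such that the owner of $z$ on $W_f$ lies in $D$. We claim that, for every edge $e=xy$ and every vertex $z$ of $H$,
$$h(x,e)+h(y,e)=\{f\in\delta(D):\pi(f)=e\},\tag{6}$$
$$\sum_{e\in E(H),\ e\ni z}h(z,e)=\delta(\{z\}\cap D).\tag{7}$$

For (6), let $f\in L(e)$. If $e\neq\pi(f)$, then the head of $f$ owns both $x$ and $y$, so $f$ does not appear in the sum. If $e=\pi(f)$, then the owners of $x$ and $y$ are the two ends of $f$. For (7), a route with $z$ as an inner vertex uses two edges at $z$, and their contributions cancel. A route with $z$ as an end uses one edge at $z$, and on it $z$ owns itself.

We now discard everything that is not shallow, and move the edges assigned below each gate up to $T_0$. Formally:

- Let $h^*(z,e):=h(z,e)$ if $z$ is shallow, and $h^*(z,e):=\emptyset$ otherwise.
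- If $z\notin V(T_0)$, let $g^*(z,e):=\emptyset$.
- If $z\in V(T_0)$ and $e$ is the edge of $T$ from $z$ to a gate, let $g^*(z,e)$ be $g(z,e)$ plus the sum of $g$ over all half-edges at vertices in the subtree of that gate.
- In the remaining case, let $g^*(z,e):=g(z,e)$.

By Fact 5(1), the sum of $g^*$ over any interval of the tour of $T_0$ is a set of type (E3). Also, $g^*(z,e)=\emptyset$ unless $e\in E(H)$. The *share* of an edge $e=xy$ of $H$ is
$$J_e:=g^*(x,e)+g^*(y,e)+h^*(x,e)+h^*(y,e).$$
The sum of $g^*$ over all half-edges is $E_0$. Together with (7), this gives
$$\sum_{e\in E(H)}J_e\equiv E_0.\tag{8}$$

To pay for the shares, we use *tokens*. A token is a basic vertex set together with a connected set of vertices of $H$, called its *site*.

| Token | Site | One for each |
|---|---|---|
| $\{v\}$ | $K(v)$ | $v\in O$ such that $K(v)$ contains a shallow vertex |
| $\beta(z)$ | $\{z\}$ | vertex $z$ that lies in $C$ or is a shallow vertex of $A^*$ |
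| $\beta(A_z)$ | $\{z\}$ | gate $z$ |

All sites consist of marked vertices. In the first row, this holds because $K(v)\subseteq M$ is connected and has at most $c$ vertices. In the other rows, $z$ lies in $M$ and has depth at most $j$. Every vertex lies in the sites of at most $c+2$ tokens. By (3) and (4), the total weight of the tokens is at most
$$w(O)+c\,w(C)+2c\,w(A^*)\le w(O)+\frac{3cq}{b}\,w(M)\le w(O)+\frac{w(O)+w(A)}q.\tag{9}$$

**Lemma 19.** *For every edge $e=xy$ of $H$, the share $J_e$ is covered by the union of the tokens whose sites contain $x$ or $y$.*

*Proof.* We distinguish three cases.

**Case (a): Neither end is shallow.** Then neither end lies in $T_0$, and $J_e=\emptyset$.

**Case (b): Only $x$ is shallow.** By (5), we have $y\in C$ and $J_e=h(x,e)\subseteq L(e)$. By Observation 7, the token $\beta(y)$ covers this set.

**Case (c): Both ends are shallow.** We have $g(x,e)+g(y,e)=\{f\in E_0:\pi(f)=e\}$. So (6) gives
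$$J_e=\{f\in E_0+\delta(D):\pi(f)=e\}+\sum_{z\in\{x,y\}}\big(g(z,e)+g^*(z,e)\big).$$
An edge $f$ of the first set has an end $v\in O$. Since $\pi(f)=e$, this end owns $x$ or $y$ on $W_f$. So $\{v\}$ is a token whose site contains $x$ or $y$.

The set $g(z,e)+g^*(z,e)$ is empty except in two situations. In the first, $z\in A^*$ and the set is $g(z,e)$, which the token $\beta(z)$ covers by Observation 7. In the second, the other end of $e$ is a gate $z'$. Then the route of every edge in the set meets $A_{z'}$, so the token $\beta(A_{z'})$ covers it. ∎

**Step 3: Sums along fundamental cycles.**

**Lemma 20.** *Let $Q$ be a fundamental cycle of $T^+$, and let $P$ be the set of edges of $H$ strictly on one side of $Q$. Then $\sum_{e\in P}J_e\equiv y$ for some $y\in\mathcal Y$.*

*Proof.* By Lemma 18, the cycle $Q$ has at most $2\ell$ marked vertices. We treat the terms $g^*$ and $h^*$ separately.

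For $g^*$, take the interval of the tour of $T^+$ given by Fact 5(2). Its restriction to the half-edges at vertices of $T_0$ is an interval of the tour of $T_0$. So the sum of $g^*$ over it is of type (E3). This sum differs from the one we want only by terms $g^*(z,e)$ with $e$ on $Q$.

If such a term is non-empty, then $z\in A\cap V(T_0)$ or the other end of $e$ is a gate. In both cases, $e$ has a marked end. There are at most $4\ell$ such edges on $Q$, and hence at most $8\ell$ such terms. Each is itself of type (E3). So the terms $g^*$ contribute a sum of at most $8\ell+1$ basic sets.

For $h^*$, let $P_z$ be the set of edges of $P$ at $z$. We must evaluate
$$\sum_{z\in V(H)}\ \sum_{e\in P_z}h^*(z,e).$$
If $z$ is not on $Q$, then $P_z$ contains all or none of the edges of $H$ at $z$. By (7), the vertex $z$ contributes a cut. If $z$ is on $Q$, then $P_z$ is an interval of the rotation at $z$. So a marked vertex of $H$ on $Q$ contributes a sum of at most $c$ sets of type (E2).

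The unmarked vertices of $Q$ form at most $2\ell$ *runs*. Each run is a maximal unmarked subpath of $Q$, or all of $Q$. A run contains no face vertex, so it lies in $H$. By (5), either all or none of its vertices are shallow. If none is, then the run contributes $\emptyset$.

Otherwise the run avoids $M$, because shallow vertices of $M$ are marked. By Lemma 17, the sets $\beta(z)$ along the run are either all disjoint from $D$ or all contained in $D$. In the first case, the run again contributes $\emptyset$. In the second, $h^*(z,e)=L(e)$ along the run, so it contributes $L(\sum_zP_z)$, where $z$ ranges over the run.

A curve that closely follows the run, on the chosen side of $Q$, crosses in turn the edges of each $P_z$ and no other edges of $H$. So $\sum_zP_z$ is a dual walk. By Observation 8, the contribution of the run is a set of type (E1), up to a cut.

In total, we have used at most $(8\ell+1)+2\ell c+2\ell\le k$ basic sets. ∎

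**Step 4: The certificate.** Apply Fact 4 to $T^+$, and root $\mathcal D$ at a leaf. Then $\mathcal D$ has at most $6n$ nodes, each with at most two children.

Let $U_\tau$ be the union of the tokens whose sites meet the bag $B_\tau$. A bag has at most $3\ell$ marked vertices, so there are at most $3\ell(c+2)\le k$ such tokens. Hence $U_\tau\in\mathcal U$.

Let $P_\tau$ be the set of edges of $H$ whose two incident faces of $\Lambda$ both lie in the subtree of $\tau$. At the root, $P_\tau=E(H)$, and we put $y_\tau:=E_0$. At any other node, $P_\tau$ consists of the edges of $H$ strictly on one side of a fundamental cycle $Q_\tau$, and we take $y_\tau$ from Lemma 20. By that lemma and (8), every node satisfies $y_\tau\equiv\sum_{e\in P_\tau}J_e$.

The sets $P_\sigma$ of the children $\sigma$ of $\tau$ are disjoint subsets of $P_\tau$. So, up to a cut, $y_\tau+\sum_\sigma y_\sigma$ is the sum of the shares of the remaining edges of $P_\tau$. Each of these edges lies on the triangle $\tau$ or on the cycle $Q_\sigma$ of a child. Since $Q_\sigma$ is the fundamental cycle of an edge of $\tau$, both ends of such an edge lie in $B_\tau$. By Lemma 19, the set $U_\tau$ covers all these shares. This verifies Condition 2 of Definition 15.

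Finally, the nodes whose bags meet the site of a given token form a subtree of $\mathcal D$. The token can contribute to $U_\tau\setminus Z_\tau$ only at the top node of this subtree. So the cost is at most the total weight of the tokens, and (9) completes the proof of Theorem 16. ∎

## 6 Computing a Near-Optimal Transversal in Polynomial Time

We now use certificates to prove the following theorem.

**Theorem 21.** *Given a weighted $c$-thickening $G$ and $0<\varepsilon\le1$, an odd cycle transversal of weight at most $(1+\varepsilon)\,\mathrm{opt}(G)$ can be computed in time $n^{O(c^8/\varepsilon^2)}$.*

### 6.1 Dynamic Programming

The shape of the certificate in Theorem 16 depends on the unknown optimum. The families $\mathcal Y$ and $\mathcal U$ depend only on the piece and on $T$, so we can search through all shapes at once.

**Lemma 22.** *For every piece, an odd cycle transversal of weight at most $\mathrm{opt}(G)+(\mathrm{opt}(G)+w(A))/q$ can be found in time $n^{O(k)}$.*

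*Proof.* We do the following for every tree $T$ from Lemma 11 and return the best result. For all $y\in\mathcal Y$ and $Z\in\mathcal U$, we store a vertex set $S(y,Z)$ such that $S(y,Z)\cup Z$ fixes $y$. Initially, $S(\emptyset,Z):=\emptyset$, and $S(y,Z):=V(G)$ for $y\ne\emptyset$.

In one *round*, we go through all $y,y_1,y_2\in\mathcal Y$ and $Z,U\in\mathcal U$, and form
$$S':=S(y_1,U)\cup S(y_2,U)\cup(U\setminus Z).$$
If $S'\cup Z$ fixes $y$ and $S'$ is lighter than $S(y,Z)$, then we replace $S(y,Z)$ by $S'$. After $6n$ rounds, we return $S(E_0,\emptyset)$. This set fixes $E_0\equiv E(G)$, so it is an odd cycle transversal. The running time is $n^{O(k)}$.

Consider any certificate for $T$. We claim that if a node $\tau$ has height $i$, then after $i+1$ rounds
$$w(S(y_\tau,Z_\tau))\le\sum_{\sigma\text{ in the subtree of }\tau}w(U_\sigma\setminus Z_\sigma).$$
Let $y_1,y_2$ be the edge sets carried by the children of $\tau$, using $\emptyset$ for a missing child. Take $U=U_\tau$ and $Z=Z_\tau$. Then $S'\cup Z$ contains $U$, so it fixes $y_1$ and $y_2$. By Condition 2, it also fixes $y_\tau+y_1+y_2$. Hence it fixes $y_\tau$ by Observation 3, and the claim follows by induction on $i$.

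At the root, the claim bounds the weight of the output by the cost of the certificate. Now apply Theorem 16. ∎

### 6.2 Final Algorithm

Let $G$ be a $c$-thickening with skeleton $H$, and set $q:=\lceil9c^2/\varepsilon\rceil$. If $G$ is bipartite, we return $\emptyset$. Otherwise, we start with $S:=V(G)$ and apply the following sub-routine $1+\lceil\log_2w(V(G))\rceil$ times.

> **Sub-Routine for Improving a Transversal $S$**
>
> 1. **Colour.** Extend a proper 2-colouring of $G\setminus S$ arbitrarily to $G$. Let $E_0$ be the set of monochromatic edges, and let $A:=K(S)$.
> 2. **Cut.** Apply Lemma 10 to $H$ and $A$ to obtain a set $C$.
> 3. **Solve the pieces.** For each component $Y$ of $H\setminus C$, let $S_Y:=\emptyset$ if $G\langle Y\rangle$ is bipartite. Otherwise, obtain $S_Y$ by applying Lemma 22 to $G\langle Y\rangle$, with the edge set $E_0\cap E(G\langle Y\rangle)$ and the drained set $A\cap Y$.
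> 4. **Combine.** Replace $S$ by $\beta(C)\cup\bigcup_YS_Y$.

We first check that Step 3 is applied to pieces. Every $f\in E_0$ has an end in $S$. That end owns an end of $\pi(f)$, so $\pi(f)$ has an end in $A$. The set $E_0\cap E(G\langle Y\rangle)$ differs from $E(G\langle Y\rangle)$ by a cut of $G\langle Y\rangle$. If this graph is not bipartite, then it contains an edge of $E_0$, so $|Y|\ge2$ and $A\cap Y\ne\emptyset$. Finally, $A\cap Y$ is $q$-drained by Lemma 10.

The new set is an odd cycle transversal by Observation 7. The graphs $G\langle Y\rangle$ are vertex-disjoint subgraphs of $G$, so their optima add up to at most $\mathrm{opt}(G)$. We also have $w(\beta(C))\le c\,w(A)/q$, $w(A)\le c\,w(S)$ and $\mathrm{opt}(G)\le w(S)$. The weight of the new set is therefore at most
$$\mathrm{opt}(G)+\frac{\mathrm{opt}(G)+(c+1)\,w(A)}q\le\mathrm{opt}(G)+\frac{3c^2}q\,w(S)\le\mathrm{opt}(G)+\frac\varepsilon3\,w(S).$$

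After $i$ applications, the weight is at most
$$\frac{\mathrm{opt}(G)}{1-\varepsilon/3}+\Big(\frac\varepsilon3\Big)^iw(V(G)).$$
The first term is at most $(1+2\varepsilon/3)\,\mathrm{opt}(G)$. For our number of applications, the second is at most $\varepsilon/3$. As $\mathrm{opt}(G)\ge1$, the total is at most $(1+\varepsilon)\,\mathrm{opt}(G)$. Since $k=O(c^4q^2)=O(c^8/\varepsilon^2)$, this proves Theorem 21. ∎

*Proof of Theorem 2.* Embed $G$ in the plane and apply Theorem 21 with $H=G$ and $c=1$. ∎

*Proof of Theorem 1.* Let $p:=2+\lceil2/\varepsilon\rceil$, and compute $R$ as in Theorem 12. Apply Theorem 21 to $G\setminus R$ with error $1/p$, and add $R$ to the result. This gives an odd cycle transversal of $G$ of size at most
$$|R|+\Big(1+\frac1p\Big)\mathrm{opt}(G\setminus R)\le\frac p{p-2}\,\mathrm{opt}(G)\le(1+\varepsilon)\,\mathrm{opt}(G).$$
As $c=O(p^3)$, the exponent in the running time is $O(c^8p^2)=O(1/\varepsilon^{26})$. ∎

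## 7 Open Problems for Future Work

Unlike the algorithm of [22], ours needs the disks themselves. They are used only in Section 4, to find cliques and to build the skeleton.

**Open problem 1.** Is there a PTAS for odd cycle transversal when a disk graph is given without a representation?

Our dynamic program lists all combinations of $k$ basic sets, so $\varepsilon$ appears in the exponent of $n$.

**Open problem 2.** Can a $(1+\varepsilon)$-approximation for disk graphs be computed in time $f(\varepsilon)\cdot n^{O(1)}$?

Theorem 1 does not cover vertex weights. If a light disk lies on the route of an edge between two heavy disks, then a cheap cut of the skeleton need not extend to a cheap cut of the graph.

**Open problem 3.** Does weighted odd cycle transversal have a PTAS on unit disk graphs?
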